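\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Hs}{\mathcal{H}^s}
\newcommand{\step}[1]{\bigskip\noindent\underline{#1}}

\title[Growth of Sobolev norms for Klein--Gordon]{Growth of Sobolev norms for the Klein--Gordon equation on generic tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On almost every flat torus of dimension $d\geq3$, the cubic Klein--Gordon equation has solutions which are arbitrarily small in $H^s$ initially and arbitrarily large at a later time. This holds for every $1<s<d-1$.
\end{abstract}

\maketitle

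\section{Introduction}

\subsection{Growth of Sobolev norms on tori}
For a Hamiltonian dispersive equation on a compact manifold, the conservation laws keep a small solution small in the energy space, but they give no control of higher Sobolev norms. Growth of these norms means that energy moves to high frequencies. Bourgain~\cite{B1,B2} asked whether this happens for the classical dispersive equations.

Much is now known for the defocusing cubic Schr\"odinger equation. On the square two-dimensional torus, Colliander, Keel, Staffilani, Takaoka and Tao~\cite{CKSTT} found, for all $s>1$ and $K>1$, a smooth solution and a time $T$ such that
\begin{equation}\label{instab}
\|u(0)\|_{H^s}\leq \frac1K\qquad\mbox{and}\qquad\|u(T)\|_{H^s}\geq K.
\end{equation}
Guardia and Kaloshin~\cite{GK} estimated the time needed for growth. Giuliani and Guardia~\cite{GG} used near resonances to obtain growth by any factor on almost every rectangular torus, and~\eqref{instab} on certain well approximable ones. Recently Chen~\cite{C2} constructed a solution on the square torus whose $H^s$ norm tends to infinity.

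\subsection{The Klein--Gordon equation}
Much less is known for the equation
\begin{equation}\tag{KG}\label{KG}
\partial_t^2u-\Delta u+mu+u^3=0,\qquad m>0,
\end{equation}
where $u$ is real valued. Most results on tori go in the direction of stability: for generic parameters and large $s$, small solutions remain small for very long times~\cite{De,BFG,BBGI}.

In the other direction, Bourgain~\cite{B1} obtained large growth for a wave equation after modifying the spectrum of the Laplacian. For the half-wave equation on the circle, which is completely resonant, large growth is due to G\'erard and Grellier~\cite{GeGr}, and unbounded orbits to Chen~\cite{C1}. Exchanges of energy between finitely many modes were constructed for resonant wave equations in~\cite{GGMP,Gi}.

To our knowledge, the analogue of~\eqref{instab} for~\eqref{KG} was not known on any flat torus. The construction of~\cite{CKSTT} rests on exact resonances and on a scaling symmetry. The mass destroys the scaling, and on a typical torus exact resonances do not move energy between different values of the dispersion relation. This leads to the following question.
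\textbf{On a typical flat torus, can a solution of~\eqref{KG} which is arbitrarily small in $H^s$, with $s>1$, become arbitrarily large?}
We answer it positively for $d\geq3$ and $1<s<d-1$.

\subsection{Reformulation}
A linear change of variables maps any flat torus to $\T^d=(\R/2\pi\Z)^d$. The symbol of $-\Delta$ becomes a positive definite quadratic form $Q$, and the dispersion relation is
$$
\omega(k)=\sqrt{Q(k)+m},\qquad k\in\Z^d.
$$
The energy will travel along the following sets of frequencies. A \textit{chain of length $J$} is a family $\Lambda$ of $3J+1$ vectors $k_0,\dots,k_J$, $p_1,\dots,p_J$, $q_1,\dots,q_J$ in $\R^d$ such that
$$
k_{j-1}+p_j=k_j+q_j\qquad\mbox{for }1\leq j\leq J.
$$
These four vectors form the $j$-th \textit{quartet}. Its two \textit{sides} are $\{k_{j-1},p_j\}$ and $\{k_j,q_j\}$, and its \textit{mismatch} is
$$
\Phi_j=\omega(k_{j-1})+\omega(p_j)-\omega(k_j)-\omega(q_j).
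$$

\subsection{Genericity}
Positive definite forms make up an open subset of $\R^D$, where $D=\frac{d(d+1)}2$.

\begin{df}
A statement holds for \textit{generic} $Q$ if it fails only on a subset of $\R^D$ of Lebesgue measure zero.
\end{df}

Our starting point is an idea of Deng, Germain and Guth~\cite{DGG}. On a generic torus, the values of a resonance function are spread as evenly as their number permits, and statements of this kind follow by averaging over the torus and applying the Borel--Cantelli lemma. In~\cite{DGG} this gives upper bounds on the number of near resonances, and then Strichartz estimates up to the refocusing time $N^{2d-2}$. We use the idea in the opposite direction: even spreading forces near resonances to exist, down to the corresponding critical scale. This requires a variance bound, in the spirit of the work of Sarnak~\cite{S} and VanderKam~\cite{V} on the eigenvalues of generic tori.

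\subsection{The expected range of exponents}
We argue \underline{heuristically} in this subsection.

\step{The time scale.} Waves of frequency $N$ and amplitude $a$ interact at the rate $\nu\sim a^2/N$. If their $H^s$ norm has order one, then $a\sim N^{-s}$. A quartet is therefore active when its mismatch is $O(N^{-1-2s})$.

\step{The number of near resonances.} A given $k_{j-1}$ belongs to about $N^{2d}$ quartets, whose mismatches fill an interval of length about $N$. On a generic torus their spacing should be $N^{1-2d}$. For the Schr\"odinger equation the same count gives $N^{2-2d}$, the inverse of the refocusing time of~\cite{DGG}. Thus for $s<d-1$ we should be able to continue a chain for as long as we wish. We should even be able to prescribe each $\Phi_j/\nu$, and so cancel the frequency shifts caused by the nonlinearity.

\step{The gain.} In the $j$-th step, a wave jumps from $k_{j-1}$ to $k_j$, drawing energy from the mode $p_j$. After $J$ steps, the energy of many low modes has been collected in one high mode. This increases the $H^s$ norm when $s>1$.

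\subsection{Obtained result}
Write $\|u(t)\|_{\Hs}=\|u(t)\|_{H^s}+\|\partial_tu(t)\|_{H^{s-1}}$.

\begin{thm}\label{main}
Let $d\geq3$ and $m>0$. For generic $Q$, for all $1<s<d-1$ and all $K>1$, there are a time $T>0$ and a smooth solution $u$ of~\eqref{KG} on $[0,T]\times\T^d$ such that
$$
\|u(0)\|_{\Hs}\leq\frac1K\qquad\mbox{and}\qquad\|u(T)\|_{\Hs}\geq K.
$$
\end{thm}

In particular, on a generic three-dimensional torus the zero solution is Lyapunov unstable in $\Hs$ for all $1<s<2$, although it is stable for $s=1$. The proof also covers the focusing and sine-Gordon equations (Remark~\ref{other}). It does not reach $s\geq d-1$ or $d=2$, it does not apply to a prescribed torus, and it does not produce an unbounded orbit.

Theorem~\ref{main} follows from Theorems~\ref{thmode}, \ref{thmgeo}, \ref{thmcount} and~\ref{thmapprox}, proved in Sections~\ref{sode} to~\ref{sapprox}. The division into a finite-dimensional model, a set of frequencies and an approximation argument in the Wiener algebra is that of~\cite{CKSTT}. The model and the way in which the frequencies are found are different. In Section~\ref{sode} we use resonances along which the nonlinear frequency shift vanishes. This device goes back to Nekhoroshev~\cite{N}; see also~\cite{Gi}.

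\subsection{Notations}
We write $A\lesssim B$ for $A\leq CB$, and $A\sim B$ when $A\lesssim B\lesssim A$. Unless we say otherwise, constants may depend on $J$ and on the other data which have been fixed, but not on the large parameters $L$ and $N$. A dyadic number is an integer power of $2$. The norm of the Wiener algebra is $\|f\|_A=\sum_k|\widehat f(k)|$.

\section{Transfer of energy along a chain}\label{sode}

In this section the members $l$ of a chain only serve as labels. Given weights $\rho_l>0$ and real numbers $\Omega_j$, let $g_j=(\rho_{k_{j-1}}\rho_{p_j}\rho_{k_j}\rho_{q_j})^{1/2}$, and consider the system
\begin{equation}\label{ode}
i\dot z_l=\frac{\partial H}{\partial\overline{z_l}},\qquad
H=H_0+4\sum_{j=1}^Jg_j\operatorname{Re}\left(e^{-i\Omega_jt}z_{k_{j-1}}z_{p_j}\overline{z_{k_j}}\,\overline{z_{q_j}}\right),
\end{equation}
where
$$
H_0=\Big(\sum_l\rho_l|z_l|^2\Big)^2-\frac12\sum_l\rho_l^2|z_l|^4.
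$$
It conserves $\sum_l|z_l|^2$, so its solutions are global.

\begin{thm}\label{thmode}
For every $J$ there are positive numbers $W_l$ which satisfy, with absolute constants,
\begin{equation}\label{sizes}
W_{k_{j-1}}+W_{p_j}=W_{k_j}+W_{q_j},\qquad W_{k_j}\sim\sqrt{j+1},\qquad W_{q_j}<W_{p_j}\sim\frac1{\sqrt j},
\end{equation}
together with numbers $\Omega_j^*\in\R$, $T_0>0$, $\gamma_0>0$ and data $z(0)$, such that:
\begin{itemize}
\item $|z_l(0)|\leq1$ for all $l$, and $z_{k_j}(0)=0$ for $j\geq1$;
\item if $|\rho_l^{-1}-W_l|<\gamma_0$ and $|\Omega_j-\Omega_j^*|<\gamma_0$ for all $l$ and $j$, the solution of~\eqref{ode} satisfies $|z_{k_J}(T_0)|>\frac12$.
\end{itemize}
\end{thm}

\subsection*{Proof of Theorem~\ref{thmode}}
By continuous dependence on the parameters, it suffices to treat $\rho_l=1/W_l$ and $\Omega_j=\Omega_j^*$.

\step{Step 1: choice of the weights.} We arrange that, for each $j$,
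\begin{equation}\label{design}
g_j=\frac14,\qquad 2\big(\rho_{k_j}+\rho_{q_j}-\rho_{k_{j-1}}-\rho_{p_j}\big)^2=\rho_{k_{j-1}}^2+\rho_{p_j}^2+\rho_{k_j}^2+\rho_{q_j}^2.
\end{equation}
Given $W=W_{k_{j-1}}$, set $W_{p_j}=tW$, $W_{q_j}=rtW$ and $W_{k_j}=(1+t-rt)W$. The second equation reads
$$
2\big(r^{-1}-1+O(t^2)\big)^2=1+r^{-2}+O(t^2).
$$
At $t=0$ it has the simple root $r=2-\sqrt3$, so it has a solution $r(t)$ near this root for small $t$. The first equation becomes $W^4t^2r(t)(1+t-r(t)t)=16$. It has a solution $t\sim W^{-2}$ if $W$ is large.

Start from a large absolute constant $W_{k_0}$. Then $W_{p_j}\sim1/W_{k_{j-1}}$ and $W_{k_j}^2-W_{k_{j-1}}^2\sim1$, which gives~\eqref{sizes}.

\step{Step 2: reduction to scalar inequalities.} Let $L$ be large, $\alpha=e^{-L}$ and $\alpha_j=\alpha L^{-j}$. In this proof, $A\preceq B$ means $A\leq L^CB$. Take the data
$$
z_{k_0}=1,\qquad z_{p_j}=1,\qquad z_{q_j}=\sqrt{\alpha_j},\qquad z_{k_j}=0\qquad(1\leq j\leq J).
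$$
Define
$$
\xi_j=|z_{p_j}|^2,\quad y_j=1-\xi_j,\quad\eta_j=|z_{q_j}|^2,\quad Z_j=-ie^{-i\Omega_jt}z_{k_{j-1}}z_{p_j}\overline{z_{k_j}}\,\overline{z_{q_j}},
$$
with the conventions $y_0=\xi_{J+1}=1$ and $\xi_0=y_{J+1}=\eta_{J+1}=0$. The equations give
$$
\dot y_j=\operatorname{Re}Z_j,\qquad\eta_j=y_j+\alpha_j,\qquad|z_{k_j}|^2=y_j-y_{j+1}=\xi_{j+1}-\xi_j.
$$
In particular $1\geq y_1\geq\dots\geq y_J\geq0$, and
\begin{equation}\label{modZ}
|Z_j|^2=(\xi_j-\xi_{j-1})\,\xi_j\,(y_j-y_{j+1})\,\eta_j.
\end{equation}
It follows that
\begin{equation}\label{crude}
|\dot\eta_j|\leq\sqrt{y_{j-1}}\,\eta_j,\qquad|\dot\xi_j|\leq\sqrt{(1+\alpha)\xi_{j+1}}\,\xi_j.
\end{equation}

View $H_0$ as a quadratic polynomial in $(y_1,\dots,y_J)$. Differentiating $Z_j$, we find
$$
\dot Z_j=\tfrac12G_j-i\big(\Omega_j-\partial_{y_j}H_0\big)Z_j+O(\xi_{j-1}\eta_j+\xi_j\eta_{j+1}).
$$
Here the error comes from the two neighboring quartets, and
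$$
G_j=|z_{k_{j-1}}|^2\xi_j\big(|z_{k_j}|^2+\eta_j\big)-|z_{k_j}|^2\eta_j\big(|z_{k_{j-1}}|^2+\xi_j\big)
$$
is real. The second equation in~\eqref{design} says that $\partial_{y_j}^2H_0=0$, so $\partial_{y_j}H_0$ does not depend on $y_j$. Let $\Omega_j^*$ be its value when $y_i=1$ for $i<j$ and $y_i=0$ for $i>j$. By the monotonicity of $y_i$ in $i$,
$$
|\Omega_j-\partial_{y_j}H_0|\lesssim\xi_{j-1}+y_{j+1}.
$$
Setting $h_j=\operatorname{Im}Z_j$ and $Y_j=y_j+\frac12\alpha_j$, we obtain
\begin{align}
\label{eqh}&|\dot h_j|\lesssim\xi_{j-1}\eta_j+\xi_j\eta_{j+1},\qquad h_j(0)=0,\\
\label{eqY}&\ddot Y_j=(1+e_j)Y_j,\qquad|e_j|\lesssim y_j+\xi_{j-1}+\eta_{j+1}/Y_j.
\end{align}

We prove by induction on $0\leq j\leq J$ that there are a time $t_j\lesssim L$ and a constant $C_j$ such that
\begin{equation}\label{ind}
\int_0^{t_j}\sqrt{y_j}\,dt\lesssim1,\qquad\xi_j(t)\lesssim e^{t_j-t}\quad\mbox{for }t_j\leq t\leq t_j+L-C_j\log L.
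\end{equation}
This is trivial for $j=0$, with $t_0=0$. For $j=J$ it gives the theorem, since $|z_{k_J}|^2=1-\xi_J$.

Assume~\eqref{ind} for $j-1$, and let $I=[t_{j-1},t_{j-1}+L+(j+1)\log L]$. By~\eqref{crude},
\begin{equation}\label{prev}
\eta_j\lesssim\alpha_j\max(1,e^{t-t_{j-1}})\ \mbox{ for }t\geq0,\qquad\xi_{j-1}\leq Ce^{t_{j-1}-t}+L^C\alpha\ \mbox{ on }I.
\end{equation}

\step{Step 3: the $j$-th quartet is switched on.} Fix a small constant $c>0$, and then a constant $C_0$ such that $\xi_{j-1}\leq c$ on the part of $I$ after $t_{j-1}+C_0$. At time $t_{j-1}+C_0$, the bounds~\eqref{crude} and~\eqref{prev} give
$$
Y_j\sim\alpha_j,\qquad|\dot Y_j|\lesssim\alpha_j,\qquad\eta_{j+1}\lesssim\alpha_{j+1}.
$$
Consider the longest subinterval of $I$ which starts at this time and on which $y_j\leq c$ and $\eta_{j+1}\leq\alpha_jL^{-1/2}$.

On this interval $|e_j|\leq\frac12$, so $\ddot Y_j\geq\alpha_j/4$, and $\dot Y_j\geq0$ after a bounded time. The ratio $v=\dot Y_j/Y_j$ solves $\dot v=1+e_j-v^2$. After another bounded time it therefore exceeds $\frac12$, and it stays above this value.

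Thus $Y_j$ grows exponentially, and $\int\sqrt{y_j}\,dt\lesssim1$. By~\eqref{crude}, $\eta_{j+1}\lesssim\alpha_{j+1}=\alpha_j/L$, so the constraint on $\eta_{j+1}$ is never reached. We also get $\int|e_j|\,dt\lesssim1$. Since $\frac d{dt}(v-1)=-(1+v)(v-1)+e_j$, this implies $\int|v-1|\,dt\lesssim1$, and hence $Y_j\sim\alpha_je^{t-t_{j-1}}$.

The interval therefore ends at a time
$$
t_j=t_{j-1}+L+j\log L+O(1),
$$
at which $y_j=c$ and $\dot y_j>0$. The first part of~\eqref{ind} holds. Moreover, \eqref{prev} and~\eqref{eqh} show that at time $t_j$
$$
\xi_{j-1}\preceq\alpha,\qquad\eta_{j+1}\lesssim\alpha,\qquad|h_j|\preceq\alpha.
$$

\step{Step 4: the transfer is completed.} Let $t_j\leq t\leq t_j+L-C_j\log L$, with $C_j\geq1$ to be chosen. By~\eqref{crude},
$$
\eta_{j+1}\lesssim\alpha e^{t-t_j}\leq L^{-C_j},\qquad\xi_j\gtrsim e^{t_j-t}\geq L^{C_j}\alpha.
$$
Suppose that $\xi_j\leq Le^{t_j-t}$ and $y_j\geq c$ up to time $t$. Then $\int_{t_j}^t\sqrt{\xi_j}\leq\log L+2$. So $\xi_{j-1}\preceq\alpha$ by~\eqref{crude}, and then $|h_j|\preceq\alpha$ by~\eqref{eqh}.

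The powers of $L$ in these two bounds do not depend on $C_j$. If $C_j$ exceeds them by one, \eqref{modZ} gives
$$
|Z_j|=\xi_jy_j\big(1+O(L^{-1})\big),\qquad|h_j|\lesssim L^{-1}|Z_j|.
$$
Hence $\operatorname{Re}Z_j$ does not vanish, and $\dot y_j=\xi_jy_j(1+O(L^{-1}))$. Integrating, $\log(y_j/\xi_j)=t-t_j+O(1)$. Thus $\xi_j\lesssim e^{t_j-t}$ and $y_j$ is increasing. This improves both assumptions, and~\eqref{ind} follows by continuity. \qed

\section{Chains without other resonances}\label{sgeo}

At high frequency the mass is negligible, and the geometry is that of the light cone. Fix a form $Q_0$, and let $|l|=\sqrt{Q_0(l)}$ and $\widehat l=(|l|,l)\in\R^{1+d}$. Let $[\cdot,\cdot]$ be the Minkowski product on $\R^{1+d}$. We abbreviate
$$
[l,l']=[\widehat l,\widehat{l'}]=|l||l'|-Q_0(l,l').
$$
This quantity is positive if $l$ and $l'$ are linearly independent.

\begin{df}
A chain is \textit{admissible} for $Q_0$ if:
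\begin{itemize}
\item[(A1)] $|k_{j-1}|+|p_j|=|k_j|+|q_j|$ for all $j$;
\item[(A2)] any two of its members are linearly independent, and each quartet spans a space of dimension three;
\item[(A3)] three distinct members satisfy
\begin{equation}\label{rel}
[l_1,l_2]=[l_1,l_3]+[l_2,l_3]
\end{equation}
only if $\{l_1,l_2\}$ is a side of a quartet and $l_3$ lies on its other side.
\end{itemize}
\end{df}

\begin{thm}\label{thmgeo}
Let $W_l$ satisfy~\eqref{sizes}, and let $\gamma>0$. For every $Q_0$ there is an admissible chain such that $\big||l|-W_l\big|<\gamma$ for all its members.
\end{thm}

\subsection*{Proof of Theorem~\ref{thmgeo}}
Take $|k_0|=W_{k_0}$ and add the quartets one at a time. Call \textit{old} the vectors already chosen, and let $k=k_{j-1}$. We look for $p=p_j$ and $q=q_j$, with lengths as close as we like to $W_{p_j}$ and $W_{q_j}$. Then $k'=k_j$ is determined, and by (A1) its length is close to $W_{k_j}$.

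\step{Step 1: choice of $p$.} Choose $p$ close to $W_{p_j}k/|k|$ such that:
\begin{itemize}
\item[(i)] $p$ is independent of each old vector;
\item[(ii)] no relation~\eqref{rel} holds between $p$ and two old vectors;
\item[(iii)] $S=\widehat k+\widehat p$ is not proportional to $\widehat l\pm\widehat{l'}$ for any distinct old vectors $l,l'$.
\end{itemize}
This is possible because each condition only asks $\widehat p$ to avoid finitely many proper affine subspaces, and no open piece of the cone lies in such a subspace.

A plane through the origin contains at most two lines of the cone. So (i) also shows that, for $l$ old, $\widehat p\pm\widehat l$ is proportional to $S$ only if it equals $\widehat p+\widehat k$.

\step{Step 2: choice of $q$.} Condition (A1) means that $q$ lies on the nondegenerate ellipsoid
$$
E=\{q:\ |q|+|k+p-q|=|k|+|p|\}.
$$
On $E$, the length $|q|$ takes all values between $\frac12(|k|+|p|\pm|k+p|)$. As $p$ is nearly parallel to $k$, these values include a neighborhood of $W_{q_j}$. It remains to see that (A2) and (A3) fail only on a nowhere dense subset of $E$. For (A2) this is clear, since $d\geq3$.

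For $q\in E$ we have $\widehat q+\widehat{k'}=S$ and $[\widehat q,S]=[q,k']=[k,p]$. Any open piece of $E$ affinely spans $\R^d$. Hence a function $q\mapsto[\widehat q,A]$ is constant on such a piece only if $A$ is proportional to $S$. The relations~\eqref{rel} which involve $q$ or $k'$ are of three kinds.
\begin{itemize}
\item Exactly one of $q,k'$ appears, together with two other vectors $l,l'$. The relation says that $[\widehat q,\widehat l\pm\widehat{l'}]$ equals a constant, where the sign is $+$ exactly when $\{l,l'\}=\{l_1,l_2\}$. By Step 1, it can hold on an open piece of $E$ only if $\{l_1,l_2\}=\{k,p\}$, which (A3) allows.
\item $\{l_1,l_2\}=\{q,k'\}$. The relation reads $[k,p]=[k,l_3]+[p,l_3]$. By (ii) this forces $l_3\in\{k,p\}$, which (A3) allows.
\item One of $q,k'$ is $l_3$, the other is $l_1$ or $l_2$, and the third vector is $l$. The relation says that $[\widehat q,\widehat l]$ equals a constant. It cannot hold on an open piece of $E$, because $[\widehat l,\widehat l]=0<[S,S]$. \qed
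\end{itemize}

\section{Near resonances on generic tori}\label{scount}

\begin{thm}\label{thmcount}
Let $\Lambda^*$ be an admissible chain for $Q_0$, let $\Omega_1^*,\dots,\Omega_J^*\in\R$, and let $\gamma>0$. There is a neighborhood $U$ of $Q_0$ such that the following holds for almost every $Q\in U$ and every $\kappa>0$. If $N$ is a large enough dyadic number, and $\delta\in[N^{-2d+\kappa},N^{-1}]$ is dyadic, there is a chain $\Lambda\subset\Z^d$ with
$$
\Big|\frac lN-l^*\Big|<\gamma\quad\mbox{for all }l\in\Lambda,\qquad\Big|\frac{\Phi_j}{N\delta}-\Omega_j^*\Big|<\gamma\quad\mbox{for all }j.
$$
Here $l^*$ is the member of $\Lambda^*$ corresponding to $l$.
\end{thm}

\subsection{The mismatch as a function of the torus}
We must show that two quartets which share a vector are resonant on almost independent sets of tori. First derivatives in $Q$ do not suffice to tell quartets apart, but second derivatives do.

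Let $v_1,\dots,v_4$ be a quartet of $\Lambda^*$, listed in any order, and let $\sigma_i=\pm1$ record the side of $v_i$. Put
$$
F(Q)=\sum_{i=1}^4\sigma_i\sqrt{Q(v_i)}.
$$
Consider variations $\dot v=(0,\dot v_2,\dot v_3,\dot v_4)$ of the quartet with $\sum\sigma_i\dot v_i=0$. They form a space of dimension $2d$. Let $\dot F(Q)$ be the derivative of $F(Q)$ in the direction $\dot v$. Below, $d$ applied to $F$ or $\dot F$ denotes the differential in $Q$ at $Q_0$.

\begin{lem}\label{jets}
We have $dF\neq0$. The variations for which $d\dot F$ is a multiple of $dF$ form a space of dimension at most two. For each nonzero variation in this space, the restriction of $\dot F$ to $\{F=0\}$ has a Hessian of rank two at $Q_0$.
\end{lem}

\begin{proof}
Choose coordinates in which $Q_0$ is Euclidean. Write $v_i=|v_i|e_i$ and $\dot v_i=a_ie_i+w_i$ with $w_i\perp e_i$. Define two distributions on the unit sphere by
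$$
\mu(f)=\sum\sigma_i|v_i|f(e_i),\qquad\dot\mu(f)=\sum\sigma_i\big(a_if(e_i)+w_i\cdot\nabla f(e_i)\big).
$$
For a small quadratic form $B$ we have $F(Q_0+B)=\mu(\sqrt{1+B})$. Hence $dF(B)=\frac12\mu(B)$ and $d^2F(B,B)=-\frac14\mu(B^2)$. The same formulas relate $\dot F$ to $\dot\mu$.

By (A1), $\mu$ annihilates affine functions. So the four distinct points $e_i$ lie on a circle $\Gamma$. By (A2), the plane of $\Gamma$ misses the origin. The restrictions of quadratic forms to $\Gamma$ are therefore all the real trigonometric polynomials of degree at most two in the angle $\phi$ on $\Gamma$.

We use Hermite interpolation on $\Gamma$. A trigonometric polynomial of degree at most $n$ can be given prescribed values at distinct points, and prescribed derivatives at some of them, provided there are at most $2n+1$ conditions. Write $\mu_n=\mu(e^{in\phi})$. Since $\mu_0=\mu_1=0$ and $\mu\neq0$, interpolation with $n=2$ gives $\mu_2\neq0$. Thus $dF\neq0$.

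Now suppose that $d\dot F=c\,dF$, and put $\lambda=\dot\mu-c\mu$. This distribution annihilates quadratic forms, hence also constants. It annihilates linear functions because $\sum\sigma_i\dot v_i=0$. Test it against $\ell\ell'$, where $\ell,\ell'$ are affine and $\ell$ vanishes on the plane of $\Gamma$. This gives
$$
\sum_{i=2}^4\sigma_i\ell'(e_i)\,w_i\cdot\nabla\ell=0.
$$
The three values $\ell'(e_i)$ are arbitrary, so every $w_i$ is tangent to $\Gamma$.

Hence $\lambda$ is a distribution on $\Gamma$, made of four point masses and three first derivatives of point masses. It determines $c$, through its mass at $e_1$, and then $\dot v$. Write $\lambda_n=\lambda(e^{in\phi})$; then $\lambda_0=\lambda_1=\lambda_2=0$. Interpolation with $n=3$ shows that $\lambda_3\neq0$ unless $\lambda=0$. The real linear map $\dot v\mapsto\lambda_3\in\mathbb C$ is thus injective, which bounds the dimension by two.

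The Hessian in the statement is the restriction of $B\mapsto-\frac14\lambda(B^2)$ to $\{\mu(B)=0\}$. Let $B=\sum_{|n|\leq2}b_ne^{in\phi}$ on $\Gamma$. The constraint says that $b_2=it\overline{\mu_2}$ with $t\in\R$, and $b_1\in\mathbb C$ is free. We have
$$
\lambda(B^2)=2\operatorname{Re}\big(\lambda_4b_2^2+2\lambda_3b_1b_2\big).
$$
Since $\lambda_3\mu_2\neq0$, this is the product of $t$ and a linear form independent of $t$. It has rank two.
\end{proof}

\subsection{A variance bound}
Fix $j$, and let $v_1$ stand for either $k_{j-1}$ or $k_j$. Given $v_1$, a quartet is determined by $\theta=(p_j,q_j)\in\R^{2d}$. We rescale frequencies by $N$, so that the mismatch divided by $N$ is
$$
F_\theta(Q)=\sum_{i=1}^4\sigma_i\sqrt{Q(v_i)+mN^{-2}}.
$$
By (A2), $\nabla_\theta F_\theta\neq0$ near the $j$-th quartet of $\Lambda^*$, for $Q$ near $Q_0$ and $N$ large.

Let $w\geq0$ be a smooth function of the quartet. Let $\psi\in C_0^\infty(\R)$ be nonnegative with integral one, and put $\psi_\delta(y)=\delta^{-1}\psi(y/\delta)$. Define
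$$
X_\delta(v_1,Q)=N^{-2d}\sum_{\theta\in N^{-1}\Z^{2d}}w(v_1,\theta)\,\psi_\delta(F_\theta(Q)),\qquad\delta_0=N^{-1/2}.
$$

\begin{lem}\label{variance}
There are $c>0$, a neighborhood $U$ of $Q_0$ and a neighborhood $\mathcal V$ of the $j$-th quartet of $\Lambda^*$ with the following property. If $w$ is supported in $\mathcal V$ and $N^{-2d}\leq\delta\leq\delta_0$, then for $N$ large, uniformly in $v_1$,
$$
\int_U|X_\delta-X_{\delta_0}|^2\,dQ\lesssim N^{-c}+N^{-2d}\delta^{-1}.
$$
\end{lem}

\begin{proof}
Let $r=N^{-c}$, and cover $U$ by $O(r^{-D})$ balls $\mathcal B$ of radius $r$, with bounded overlap. Take smooth cutoffs $\chi_{\mathcal B}\geq0$ adapted to these balls, with $\sum\chi_{\mathcal B}\geq1$ on $U$. Put $\widetilde\psi=\psi_\delta-\psi_{\delta_0}$. We have to bound
\begin{equation}\label{pairs}
N^{-4d}\sum_{\mathcal B}\sum_{\theta,\theta'}\Big|\int\widetilde\psi(F_\theta)\,\widetilde\psi(F_{\theta'})\,\chi_{\mathcal B}\,dQ\Big|,
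\end{equation}
where $\theta,\theta'$ run over the support of $w(v_1,\cdot)$. Since $|\nabla_QF_\theta|\gtrsim1$, the terms $\theta=\theta'$ contribute $O(N^{-2d}\delta^{-1})$. Call a pair $\theta\neq\theta'$ \textit{transversal} on $\mathcal B$ if $|\nabla_QF_\theta\wedge\nabla_QF_{\theta'}|\geq C_1r$ at the center of $\mathcal B$, where $C_1$ is a large constant.

\step{Step 1: transversal pairs.} For such a pair, $(F_\theta,F_{\theta'})$ can be completed to a system of coordinates on $\mathcal B$. The coordinate map and its inverse have $C^2$ norms $O(r^{-C})$. So the image of the measure $\chi_{\mathcal B}\,dQ$ under $(F_\theta,F_{\theta'})$ has a density with Lipschitz constant $O(r^{-C})$.

The function $\widetilde\psi$ has integral zero, has $L^1$ norm at most two, and is supported in $|y|\lesssim\delta_0$. The integral in~\eqref{pairs} is therefore $O(r^{-C}\delta_0)$. These pairs contribute $O(r^{-C-D}N^{-1/2})$ in total.

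\step{Step 2: a bound valid for all pairs.} Let $\theta\neq\theta'$ and $\delta_1,\delta_2\geq N^{-2d}$. We claim that
\begin{equation}\label{sublevel}
\big|\{Q\in\mathcal B:\ |F_\theta|\leq\delta_1,\ |F_{\theta'}|\leq\delta_2\}\big|\lesssim r^{D-3}\,\frac{\delta_1\delta_2}{|\theta-\theta'|}\,\log N.
\end{equation}
Consider $G=(F_{\theta'}-F_\theta)/|\theta'-\theta|$. If $\mathcal V$ is small and $N$ is large, $G$ is close in $C^3$ to one of the functions $\dot F$ with $|\dot v|\sim1$. These functions form a compact family. By Lemma~\ref{jets}, if $U$ and $\mathcal V$ are small enough, each level set of $F_\theta$ has coordinates, with uniform bounds, in which one of the following holds:
\begin{itemize}
\item $|\partial_1G|\gtrsim1$;
\item the Hessian of $G$ in the first two variables stays close to an invertible matrix, whose inverse is uniformly bounded.
\end{itemize}
Fix the remaining $D-3$ variables. In both cases, for any $y$ and $\epsilon>0$, the planar set $\{|G-y|\leq\epsilon\}$ has area $O(\epsilon\log(2+\epsilon^{-1}))$.

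This is immediate in the first case. In the second, the planar gradient $\nabla G$ is bi-Lipschitz. The region $|\nabla G|\leq\sqrt\epsilon$ then has area $O(\epsilon)$. Each dyadic region $|\nabla G|\sim b$ has diameter $O(b)$, so it meets $\{|G-y|\leq\epsilon\}$ in area $O(\epsilon)$.

Taking $\epsilon=\delta_2/|\theta-\theta'|$, and integrating over the remaining variables and over the level of $F_\theta$, gives~\eqref{sublevel}.

\step{Step 3: the other pairs.} Fix $\mathcal B$. Only those $\theta$ for which $|F_\theta|\lesssim r$ at the center of $\mathcal B$ contribute. There are $O(rN^{2d})$ of them, since $\nabla_\theta F_\theta\neq0$.

By Lemma~\ref{jets}, the map sending $\theta'$ to the direction of $\nabla_QF_{\theta'}$ has rank at least $2d-2\geq4$. For given $\theta$, the number of $\theta'$ which are not transversal to $\theta$ is thus $O(r^4N^{2d})$. Treating $|\theta-\theta'|\geq r$ and $|\theta-\theta'|<r$ separately, the sum over these $\theta'$ satisfies
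$$
\sum\frac1{|\theta-\theta'|}\lesssim(r^3+r^{2d-1})N^{2d}\lesssim r^3N^{2d}.
$$
By~\eqref{sublevel}, the contribution of these pairs to~\eqref{pairs} is at most a constant times
$$
r^{-D}\cdot r\cdot r^3\cdot r^{D-3}\log N=r\log N.
$$
Choosing $c$ small, and then halving it, proves the lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{thmcount}}
For the $j$-th quartet, we take $\psi$ supported in $(\Omega_j^*-\gamma,\Omega_j^*+\gamma)$, and a weight $w_j$ to be chosen. Write $X^+_{j,\delta}$ for the function $X_\delta$ with $v_1=k_{j-1}$, and $X^-_{j,\delta}$ for the one with $v_1=k_j$. They count the quartets leaving and entering a given vector.

\step{Step 1: the count at the coarse scale.} The sum defining $X^\pm_{j,\delta_0}$ differs from the corresponding integral in $\theta$ by $O(N^{-1}\delta_0^{-1})=o(1)$. Since $\nabla_\theta F_\theta\neq0$, this integral is bounded. It is also bounded below if $w_j$ is positive at the $j$-th quartet of $\Lambda^*$, provided $v_1$ and $Q$ are close enough to their reference values.

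We can thus choose a ball $B_J$ around $k_J^*$, and then $w_J,B_{J-1},w_{J-1},\dots,B_0$ in this order, and finally $U$, such that:
\begin{itemize}
\item Lemma~\ref{variance} applies to each $w_j$;
\item on the support of $w_j$, all four vectors are within $\gamma$ of the corresponding members of $\Lambda^*$, and $k_j\in B_j$;
\item for $Q\in U$ and $N$ large, $X^+_{j,\delta_0}\gtrsim1$ on the ball $B_{j-1}$ around $k_{j-1}^*$, and $X^-_{j,\delta_0}\lesssim1$ everywhere.
\end{itemize}

\step{Step 2: the Borel--Cantelli argument.} It suffices to consider a fixed rational $\kappa>0$. Put
$$
\mathcal E_{N,\delta}(Q)=N^{-d}\sum_{j,\pm}\ \sum_{v_1\in N^{-1}\Z^d}\big|X^\pm_{j,\delta}(v_1,Q)-X^\pm_{j,\delta_0}(v_1,Q)\big|^2.
$$
By Lemma~\ref{variance}, $\int_U\mathcal E_{N,\delta}\,dQ\lesssim N^{-c}+N^{-\kappa}$. This is summable over all dyadic $N$ and all dyadic $\delta\in[N^{-2d+\kappa},N^{-1}]$. So for almost every $Q\in U$ we have $\mathcal E_{N,\delta}(Q)\to0$ as $N\to\infty$, uniformly in $\delta$. Fix such a $Q$.

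\step{Step 3: joining the quartets.} Let $S_0=B_0\cap N^{-1}\Z^d$. Let $S_j\subset B_j$ be the set of vectors $k_j$ which belong to a quartet in $N^{-1}\Z^d$ with $k_{j-1}\in S_{j-1}$ and $w_j\psi_\delta(F_\theta(Q))>0$. Counting these quartets with their weights from both ends gives
$$
\sum_{v_1\in S_{j-1}}X^+_{j,\delta}(v_1,Q)\leq\sum_{v_1\in S_j}X^-_{j,\delta}(v_1,Q).
$$
By Steps 1 and 2 and the Cauchy--Schwarz inequality, $\#S_{j-1}\lesssim\#S_j+o(N^d)$. By induction $\#S_J\gtrsim N^d$, and in particular $S_J$ is not empty. Tracing a point of $S_J$ back to $S_0$ and multiplying by $N$ gives the desired chain. \qed

\section{From the chain to the equation}\label{sapprox}

Let $\Lambda^*$ be admissible for $Q_0$. Consider a form $Q$ and a chain $\Lambda\subset\Z^d$ such that $Q$ is within $\gamma$ of $Q_0$, and $\Lambda/N$ is within $\gamma$ of $\Lambda^*$. Given an amplitude $a>0$, set
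\begin{equation}\label{scaling}
\nu=\frac{3a^2}{2N},\qquad\rho_l=\frac N{\omega(l)},\qquad\Omega_j=\frac{\Phi_j}\nu.
\end{equation}
Let $z$ solve~\eqref{ode} with $|z_l(0)|\leq1$, and define
$$
u_0(t,x)=2\operatorname{Re}\sum_{l\in\Lambda}V_l(t)e^{i(l\cdot x-\omega(l)t)},\qquad V_l(t)=a\sqrt{\rho_l}\,z_l(\nu t).
$$

\begin{thm}\label{thmapprox}
Let $\gamma$ be small enough, depending on $\Lambda^*$ and $Q_0$. Fix $M$ and $T_0$, and suppose that $|\Omega_j|\leq M$ for all $j$. If $N$ is large and $aN$ is small, then~\eqref{KG} has a smooth solution $u$ on $[0,T_0/\nu]$ with
$$
\|(u-u_0)(0)\|_{\Hs}\lesssim a^3N^s,\qquad\sup_{0\leq t\leq T_0/\nu}\|u(t)-u_0(t)\|_A\lesssim Na^3.
$$
\end{thm}

\subsection{Two bounds on small divisors}
Write $\{k,l\}=\omega(k)\omega(l)-Q(k,l)$, so that $\{l,l\}=m$. For signs $\sigma_i$ and vectors $l_i$, put $\zeta=\sum_{i=1}^3\sigma_il_i$ and $\tau=\sum_{i=1}^3\sigma_i\omega(l_i)$. Then
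\begin{equation}\label{symbol}
\tau^2-\omega(\zeta)^2=2m+2\sum_{i<j}\sigma_i\sigma_j\{l_i,l_j\}.
\end{equation}
For $l,l'\in\Lambda$, the number $N^{-2}\{l,l'\}$ is close to $[l^*,l'^*]$. We say that two terms \textit{cancel} if they have the same vector and opposite signs.

\begin{lem}\label{divisors}
If $\gamma$ is small and $N$ is large, the following holds.
\begin{itemize}
\item[(a)] Let $l_1,l_2,l_3\in\Lambda$. Then $|\tau^2-\omega(\zeta)^2|\gtrsim1$, with two exceptions: two terms cancel; or two terms of equal sign form a side of a quartet, and the third has the opposite sign and lies on the other side.
\item[(b)] There is $c>0$ such that, if $l_1,l_2\in\Lambda$, the first two terms do not cancel, and $|l_3|\leq cN$, then $|\tau\pm\omega(\zeta)|\gtrsim N^{-1}$ for both signs.
\end{itemize}
\end{lem}

\begin{proof}
(a) If the three terms are equal, \eqref{symbol} equals $8m$. In all other nonexceptional cases it has size $N^2$, by (A2) and (A3).

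(b) Since $|\tau|+\omega(\zeta)\lesssim N$, it suffices to bound~\eqref{symbol} from below in absolute value. If $l_1\neq l_2$, the term $\{l_1,l_2\}\gtrsim N^2$ dominates when $c$ is small. If $l_1=l_2$, then~\eqref{symbol} equals $4m\pm4\{l_1,l_3\}$. The Cauchy--Schwarz inequality and $\omega(l_1)\geq2\omega(l_3)$ give
$$
\{l_1,l_3\}\geq\frac m2\left(\frac{\omega(l_1)}{\omega(l_3)}+\frac{\omega(l_3)}{\omega(l_1)}\right)\geq\frac54m,
$$
and the claim follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thmapprox}}
Let $\mathcal L=\partial_t^2-\Delta+m$. We have $|V_l|\lesssim a$, $|\dot V_l|\lesssim a\nu$ and $|\ddot V_l|\lesssim a\nu^2$.

\step{Step 1: an approximate solution.} Expand $u_0^3$. The exceptional terms of Lemma~\ref{divisors}(a) add up to $2\operatorname{Re}\sum_lR_le^{i(l\cdot x-\omega(l)t)}$, where
$$
R_l=3\Big(2\sum_{l'}|V_{l'}|^2-|V_l|^2\Big)V_l+6\sum V_{l_1}V_{l_2}\overline{V_{l_3}}\,e^{\mp i\Phi_jt}.
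$$
The last sum is over the quartets containing $l$. In it, $l_3$ is the vector on the same side as $l$, and $l_1,l_2$ form the other side. The upper sign is taken when $l\in\{k_j,q_j\}$.

With the normalization~\eqref{scaling}, the system~\eqref{ode} says exactly that $2i\omega(l)\dot V_l=R_l$. So these terms cancel $\mathcal Lu_0$, up to an error $O(a\nu^2)$.

The other terms of $u_0^3$ have the form $a^3b(\nu t)e^{i(\zeta\cdot x-\tau t)}$, with $b$ bounded in $C^2$. Let $u_1$ be the sum of the corresponding terms
$$
\frac{a^3b(\nu t)}{\tau^2-\omega(\zeta)^2}\,e^{i(\zeta\cdot x-\tau t)}.
$$
Since $|\zeta|+|\tau|\lesssim N$ and $N\nu\sim a^2$, Lemma~\ref{divisors}(a) gives
$$
\|u_1\|_A\lesssim a^3,\qquad\|u_1\|_{\Hs}\lesssim a^3N^s,\qquad\big\|\mathcal L(u_0+u_1)+(u_0+u_1)^3\big\|_A\lesssim a^5.
$$

\step{Step 2: the equation for the error.} Let $u$ be the solution with the same Cauchy data as $u_0+u_1$. By the local theory in the Wiener algebra, it exists and is smooth as long as $\|u\|_A$ stays bounded. Put $f=u-u_0-u_1$ and
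$$
f_k=\frac12\Big(\widehat f(k)+\frac i{\omega(k)}\partial_t\widehat f(k)\Big),\qquad\mbox{so that}\quad\widehat f(k)=f_k+\overline{f_{-k}}.
$$
Let $\mathcal N(t)=\sum_k|f_k(t)|$, and assume that $\mathcal N\leq a/N$ on $[0,t]$. Then
$$
i\dot f_k=\omega(k)f_k+\frac1{2\omega(k)}\Big(3\widehat{u_0^2f}(k)+\widehat{\mathcal R}(k)\Big),\qquad\|\mathcal R\|_A\lesssim a^5+\nu\mathcal N.
$$
The cancelling pairs in $3u_0^2$ add up to $\Sigma(t)=6\sum_l|V_l(t)|^2$. Define
$$
\widetilde f_k=f_k\exp\Big(i\omega(k)t+\frac i{2\omega(k)}\int_0^t\Sigma\Big).
$$
The equation gives at once, with $c$ as in Lemma~\ref{divisors}(b),
\begin{equation}\label{high}
\sum_k|\partial_t\widetilde f_k|\lesssim a^2\mathcal N+a^5,\qquad\sum_{|k|>cN}|\partial_t\widetilde f_k|\lesssim\nu\mathcal N+a^5.
\end{equation}

\step{Step 3: the low frequencies.} For $|k|\leq cN$, the rate $a^2$ in~\eqref{high} is too large, and we use oscillations. Apart from the contribution of $\mathcal R$, the derivative $\partial_t\widetilde f_k$ is a sum of a bounded number of terms
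$$
B(t)e^{i\Theta t}\widetilde f_{k'}\qquad\mbox{or}\qquad B(t)e^{i\Theta t}\overline{\widetilde f_{-k'}}.
$$
Here $k-k'$ belongs to a fixed set of bounded cardinality, $|B|\lesssim a^2$ and $|\dot B|\lesssim a^4$.

In every such term $|\Theta|\gtrsim N^{-1}$. Indeed, the term $\Sigma f_k$ has been removed, the term $\Sigma\overline{f_{-k}}$ has $\Theta=2\omega(k)$, and Lemma~\ref{divisors}(b) applies to the others. Integrating by parts in time, and using~\eqref{high} and $f_k(0)=0$, we get
$$
\sum_{|k|\leq cN}|f_k(t)|\lesssim Na^2\mathcal N(t)+\int_0^t\Big(Na^2(a^2\mathcal N+a^5)+\nu\mathcal N+a^5\Big)\,dt'.
$$

\step{Step 4: conclusion.} Since $aN$ is small, so is $Na^2$, and $Na^4\leq\nu$. Adding the high frequencies,
$$
\mathcal N(t)\lesssim\int_0^t(\nu\mathcal N+a^5)\,dt'.
$$
Gronwall's lemma gives $\mathcal N(t)\lesssim a^5/\nu\sim Na^3$ for $t\leq T_0/\nu$. This is much smaller than $a/N$, so the assumption made in Step 2 holds on the whole interval. \qed

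\subsection{Proof of Theorem~\ref{main}}
Fix $J$ and $Q_0$. Take $W_l,\Omega_j^*,T_0,\gamma_0$ and $z(0)$ from Theorem~\ref{thmode}, with $\gamma_0<\frac12\min W_l$. Take an admissible chain $\Lambda^*$ from Theorem~\ref{thmgeo}, with lengths within $\gamma_0/2$ of the $W_l$.

Apply Theorem~\ref{thmcount} with $\gamma<\gamma_0$ small, and shrink $U$ if necessary. Then, for $N$ large, the chains it produces satisfy $|\rho_l^{-1}-W_l|<\gamma_0$, and Theorem~\ref{thmapprox} applies to them. For each $J$, countably many such sets $U$ cover all positive definite forms. We remove the corresponding null sets, for all $J$. Let $Q$ be one of the remaining forms, and let $1<s<d-1$ and $K>1$.

For given $J$ and large dyadic $N$, choose $a$ such that $\delta=\frac32a^2N^{-2}$ is dyadic and
\begin{equation}\label{amplitude}
\frac{c_0}{2K^2}<a^2N^{2s}J^{1/2}\leq\frac{c_0}{K^2},
\end{equation}
where $c_0$ is a small constant. As $N\to\infty$ we have $aN\to0$, because $s>1$. We also have $\delta\in[N^{-2d+\kappa},N^{-1}]$ with $\kappa=d-1-s$, because $s<d-1$.

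Theorem~\ref{thmcount} thus provides a chain. Since $N\delta=\nu$, it satisfies $|\Omega_j-\Omega_j^*|<\gamma_0$. Let $u$ be the solution given by Theorem~\ref{thmapprox}, and let $T=T_0/\nu$.

In the two estimates below, the implicit constants depend only on $Q$, $m$ and $s$, and $o(1)$ refers to $N\to\infty$ with $J$ fixed. By~\eqref{sizes}, and since $z_{k_j}(0)=0$ for $j\geq1$,
$$
\|u(0)\|_{\Hs}^2\lesssim a^2N^{2s}\Big(W_{k_0}^{2s-1}+\sum_{j=1}^JW_{p_j}^{2s-1}+o(1)\Big)\lesssim a^2N^{2s}J^{1/2}.
$$
By~\eqref{amplitude}, this is at most $K^{-2}$ if $c_0$ is small. On the other hand,
$$
|\widehat u(T,k_J)|\geq a\sqrt{\rho_{k_J}}\,\Big(\frac12-o(1)\Big),
$$
and therefore
$$
\|u(T)\|_{\Hs}^2\gtrsim a^2N^{2s}W_{k_J}^{2s-1}\sim a^2N^{2s}J^{s-\frac12}\gtrsim\frac{c_0J^{s-1}}{K^2}.
$$
Choosing first $J$ and then $N$ large enough gives $\|u(T)\|_{\Hs}\geq K$. \qed

\begin{rem}\label{other}
Theorem~\ref{main} remains true if $u^3$ is replaced by any function $\pm u^3+O(u^5)$ which is real analytic near zero. The higher order terms contribute $O(a^5)$ to $\mathcal R$. For the minus sign, apply Theorem~\ref{thmcount} with $-\Omega_j^*$ in place of $\Omega_j^*$, and use $\overline{z_l}$ in the definition of $V_l$. After multiplying $u$ by a constant, this covers the sine-Gordon equation $\partial_t^2u-\Delta u+\sin u=0$.
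\end{rem}

\begin{thebibliography}{99}

\bibitem{BBGI} D. Bambusi, J. Bernier, B. Gr\'ebert and R. Imekraz, \emph{Almost global existence for Hamiltonian PDEs on compact manifolds}, preprint (2025).

\bibitem{BFG} J. Bernier, E. Faou and B. Gr\'ebert, \emph{Long time behavior of the solutions of NLW on the $d$-dimensional torus}, Forum Math. Sigma 8 (2020), e12.

\bibitem{B1} J. Bourgain, \emph{On the growth in time of higher Sobolev norms of smooth solutions of Hamiltonian PDE}, Internat. Math. Res. Notices (1996), 277--304.

\bibitem{B2} J. Bourgain, \emph{Problems in Hamiltonian PDE's}, Geom. Funct. Anal. (2000), Special Volume, Part I, 32--56.

\bibitem{C1} X. Chen, \emph{Infinite cascades for the defocusing cubic half-wave equation on the torus}, arXiv:2609.24930.

\bibitem{C2} X. Chen, \emph{Infinite cascades for the defocusing cubic nonlinear Schr\"odinger equation on the square torus}, arXiv:2611.24906.

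\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, \emph{Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation}, Invent. Math. 181 (2010), 39--113.

\bibitem{De} J.-M. Delort, \emph{On long time existence for small solutions of semi-linear Klein--Gordon equations on the torus}, J. Anal. Math. 107 (2009), 161--194.

\bibitem{DGG} Y. Deng, P. Germain and L. Guth, \emph{Strichartz estimates for the Schr\"odinger equation on irrational tori}, J. Funct. Anal. 273 (2017), 2846--2869.

\bibitem{GeGr} P. G\'erard and S. Grellier, \emph{Effective integrable dynamics for a certain nonlinear wave equation}, Anal. PDE 5 (2012), 1139--1155.

\bibitem{Gi} F. Giuliani, \emph{Transfers of energy through fast diffusion channels in some resonant PDEs on the circle}, Discrete Contin. Dyn. Syst. 41 (2021).

\bibitem{GG} F. Giuliani and M. Guardia, \emph{Sobolev norms explosion for the cubic NLS on irrational tori}, arXiv:2110.15845.

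\bibitem{GGMP} F. Giuliani, M. Guardia, P. Martin and S. Pasquali, \emph{Chaotic-like transfers of energy in Hamiltonian PDEs}, Comm. Math. Phys. 384 (2021), 1227--1290.

\bibitem{GK} M. Guardia and V. Kaloshin, \emph{Growth of Sobolev norms in the cubic defocusing nonlinear Schr\"odinger equation}, J. Eur. Math. Soc. 17 (2015), 71--149.

\bibitem{N} N. N. Nekhoroshev, \emph{An exponential estimate of the time of stability of nearly integrable Hamiltonian systems}, Russian Math. Surveys 32 (1977), no. 6, 1--65.

\bibitem{S} P. Sarnak, \emph{Values at integers of binary quadratic forms}, in Harmonic analysis and number theory, CMS Conf. Proc. 21 (1997), 181--203.

\bibitem{V} J. VanderKam, \emph{Correlations of eigenvalues on multi-dimensional flat tori}, Comm. Math. Phys. 210 (2000), 203--223.

\end{thebibliography}

\end{document}
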